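# THE STABILITY CONJECTURE IN A HÖLDER TOPOLOGY FOR PARTIALLY HYPERBOLIC DIFFEOMORPHISMS WITH ONE-DIMENSIONAL CENTER

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a $C^2$ partially hyperbolic diffeomorphism of a closed manifold, with a one-dimensional center bundle whose orientation is preserved. For an explicit $\alpha>0$ we prove that if $f$ is structurally stable under $C^{1+\alpha}$-small perturbations, then it satisfies Axiom A and strong transversality. This establishes the stability conjecture of Palis and Smale for these maps in a topology finer than $C^1$. Nothing is assumed about the dimension, transitivity, integrability of the center, or the size of the conjugacies.

**AMS subject classification:** 37C20, 37D30

## 1. Introduction

In what follows $M$ is a closed smooth manifold, and diffeomorphisms of $M$ are of class $C^2$ unless otherwise stated. The principal results are Theorem 1.3, on structural stability, and Theorem 1.5, the criterion for uniform contraction on which it rests.

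**Terminology.** We call $f$ *$C^r$-stable* if every diffeomorphism close enough to $f$ in the $C^r$ topology is topologically conjugate to $f$. The conjugacy need not be near the identity. The chain recurrent set is $CR(f)$, and its chain equivalence classes are called *classes*. A *trapping region* is an open set $V$ with $f(\overline V)\subset V$.

We assume throughout:

**Hypothesis 1.1.**

(i) There is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ with $\dim E^c=1$. For some Riemannian metric and some $\nu<1$, writing $D(x)=\|Df|E^c_x\|$, we have
$$\|Df|E^s_x\|\le \nu\min(1,D(x)),\qquad \|(Df|E^u_x)^{-1}\|\le \nu/\max(1,D(x)).$$

(ii) $E^c$ has an orientation preserved by $Df$.

(iii) $\theta\in(0,1)$ is such that the splitting of every diffeomorphism $C^1$-close to $f$ is $\theta$-Hölder.

Condition (iii) only names a constant, since such a $\theta$ always exists [10, 14]. Conditions (i) and (ii) are $C^1$-open. They hold, for example, near time-one maps of Anosov flows and near rotation extensions of Anosov diffeomorphisms.

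A periodic orbit of a map near $f$ has a positive *center multiplier*. The orbit is *center-contracting* or *center-expanding* according as this number is $<1$ or $>1$.

**The stability conjecture and the main theorem.** Palis and Smale [13] conjectured that structural stability is equivalent to Axiom A together with strong transversality. For $C^1$ perturbations this is known:

**Theorem 1.2** (Robbin [17], Mañé [11]). *A diffeomorphism satisfies Axiom A and strong transversality if and only if it is conjugate to all $C^1$ diffeomorphisms in some $C^1$ neighborhood of it.*

For $r>1$, stability is a weaker assumption and the perturbation lemmas used by Mañé are unavailable; see Pujals [15]. On surfaces with a dominated splitting, distortion estimates can replace them (Pujals and Sambarino [16]). For a center lying between two strong bundles, the earlier results that I know of require quantitative control of the conjugacy or extra structure. Franks [5] assumes that the conjugacy is Lipschitz in the size of the perturbation. The closest work is that of Correa and Pujals [2]. They prove hyperbolicity of an invariant line bundle when translations along it are conjugate to $f$ by maps that are Hölder in the parameter, with exponent above $1/2$. They also treat skew products under sign conditions on the fiber maps.

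**Theorem 1.3.** *Let $f$ satisfy Hypothesis 1.1 and let $0<\alpha\le\theta/6$. Then $f$ is $C^{1+\alpha}$-stable if and only if it satisfies Axiom A and strong transversality.*

**Corollary 1.4.** *If such an $f$ is $C^{1+\alpha}$-stable, it is $C^1$-stable. If moreover $f$ is transitive or preserves a volume, it is Anosov.*

The corollary follows at once from Theorems 1.2 and 1.3, since $CR(f)=M$ in the last two cases.

**Barriers and the contraction theorem.** A compact invariant set $K$ *has small barriers* if there is a constant $C_0$ with the following property. For every $\epsilon>0$ there are a trapping region $N\supset K$, a number $m>0$ and a function $t:N\to[m,\epsilon]$, not necessarily continuous, such that
$$t(fx)\ge D(x)t(x)-C_0t(x)^2. \tag{1.1}$$
This is a form of Lyapunov stability along the center, akin to the trapping strips of Crovisier [3]. It involves no rate of contraction.

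**Theorem 1.5.** *Let $0<\alpha\le\theta/6$ and let $K$ have small barriers. Suppose there is a trapping region $V\supset K$ such that no diffeomorphism $C^{1+\alpha}$-close to $f$ has a center-expanding periodic orbit meeting $V$. Then $E^c$ is uniformly contracted on $K$.*

The proof uses pseudo-orbits whose points carry radii. The radii evolve by an order-preserving rule, and a larger radius permits larger jumps. In a shortest closed pseudo-orbit of this kind, the points turn out to be so far apart that a $C^{1+\alpha}$-small perturbation removes all the jumps.

Several ingredients have precedents. Shortcuts in pseudo-orbits occur in the $C^1$ connecting lemmas [8, 1]. Pushing along the center is used in [2] and in the $C^r$ closing lemmas of Gan and Shi [7] and Shi and Wang [18]. Lemma 2.1(a) is a variant of the shadowing lemma of Liao and Gan [6], and Lemma 2.2 is a Hölder form of Franks' lemma [4]. Section 4 uses Hirsch's argument [9] that a strictly preserved order relation which holds at one point of a chain transitive set holds on all of it.

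## 2. Preliminaries

**The linear model.** Embed $M$ isometrically in $\mathbf R^d$, and let $\pi$ be the nearest point projection of a tubular neighborhood. Maps, functions and splittings on $M$ are extended by composing with $\pi$. For open $V\subset M$, "$x\in V$" means $\pi x\in V$. We add the normal space to $E^s$, so that $\mathbf R^d=E^s_x\oplus E^c_x\oplus E^u_x$.

Let $P^s_x,P^u_x$ be the projections and $P^{cs}_x=I-P^u_x$. Let $Z(x)$ be the positive unit vector of $E^c_x$, and let $\omega_x(v)$ be the coefficient of $Z(x)$ in $v$. Put $\varphi=\log D$. All these objects are $\theta$-Hölder in $x$.

Fix a smooth vector field $X$ with $\omega(X)>1$ and flow $X_\tau$. For any diffeomorphism $g$ put
$$g_\tau=X_\tau\circ g .$$

For $x'$ near $f(x)$, define a linear map $L=L_{x,x'}$ as $P^s_{x'}Df(\pi x)$ on $E^s_x$, as $P^u_{x'}Df(\pi x)$ on $E^u_x$, and by $LZ(x)=D(x)Z(x')$. After a slight increase of $\nu$, it satisfies the inequalities of Hypothesis 1.1(i). If $\operatorname{dist}(x,M)$, $|x'-f(x)|$, $|\tau|$, $|\kappa|$ and $|e|$ are at most $\delta$, then
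$$f_{\tau+\kappa}(x+e)=f_\tau(x)+Le+\kappa X(x')+O\big(\delta^\theta(|e|+|\kappa|)\big). \tag{2.1}$$
Along a sequence $(x_k)$ we write $L_k=L_{x_k,x_{k+1}}$ and $D_k=D(x_k)$.

**Tracing.** Put $\beta=\theta/5$. Since $\beta<1/5$ and $\alpha\le 5\beta/6$,
$$\alpha(1+\beta)<\beta. \tag{2.2}$$

Let $\sigma_*>0$ be small. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\sigma_*$. All $O$ and $o$ estimates are uniform in the lengths of the sequences involved.

A *state* is a pair $(x,\sigma)$ with $0<\sigma\le\sigma_*$ and $\operatorname{dist}(x,M)\le\sigma$. We call $\sigma$ its *radius*. The *capacity* of a sequence of states is $\sum\sigma_k^{2\beta}$, summed over its steps $k\to k+1$.

**Lemma 2.1.** *Let $(x_k,\sigma_k)$ be states indexed by a finite interval or by $\mathbf Z/n$, and let $|\tau|\le\min\sigma_k^{1/2}$. Put*
$$q_k=\frac{\sigma_{k+1}}{D_k\sigma_k},\qquad j_k=\frac{|x_{k+1}-f_\tau(x_k)|}{\sigma_k}.$$
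*Assume $\sigma_{k+1}\ge\nu^{3/4}\min(1,D_k)\sigma_k$, and let $\epsilon_k\ge0$ satisfy $\sum\epsilon_k=o(1)$.*

*(a) Suppose $q_k\le\exp(\epsilon_k-\sigma_k^{2\beta}/4)$ and $j_k\le\sigma_k^{2\beta}+\epsilon_k$. In the cyclic case suppose also that the capacity is at least $1/2$. Then $f_\tau$ has an orbit $(y_k)$, with the same index set, such that $|y_k-x_k|=O(\sigma_k)$.*

*(b) Suppose the sequence is cyclic, $q_k\le e^{\epsilon_k}$ and $\sum(j_k+\sigma_k^{2\beta})=O(1)$. Then some $f_{\tau+\kappa}$ has an orbit $(y_k)_{k\in\mathbf Z/n}$ with $|y_k-x_k|+|\kappa|=O(\sigma_k)$ for all $k$.*

*Proof.* For $y_k=x_k+e_k$, the orbit equation has the form
$$e_{k+1}=L_ke_k+\kappa X(x_{k+1})+z_k, \tag{2.3}$$
where $z_k$ is continuous in $(e_k,\kappa)$. Consider the box $|e_k|\le R\sigma_k$, $|\kappa|\le R\min\sigma_k$. If $\sigma_*$ is small in terms of $R$, then (2.1) gives $|z_k|\le(j_k+\sigma_k^{2\beta})\sigma_k$ on the box, because $\theta/2>2\beta$.

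We solve (2.3) linearly for any prescribed $z_k$ obeying this bound, with estimates independent of $R$. For large $R$, Brouwer's theorem then completes the proof.

The numbers $\xi_k=\omega_{x_k}(e_k)/\sigma_k$ must satisfy
$$\xi_k=q_k\xi_{k+1}-\kappa c_k-\zeta_k,$$
where $c_k>0$ is comparable to $1/\sigma_k$ and $\zeta_k=O(j_k+\sigma_k^{2\beta})$.

In case (a) take $\kappa=0$ and $\xi_k=-\sum_{i\ge k}q_k\cdots q_{i-1}\zeta_i$, the sum being infinite in the cyclic case. The product is at most $2\exp(-\frac18\sum_{k\le l<i}\sigma_l^{2\beta})$, so $\xi_k=O(1)$.

In case (b) put $W=\sum c_k$ and $Q_k=q_0\cdots q_{k-1}$, and impose $\kappa=\xi_0/W$. Periodicity becomes
$$\Big(1-Q_n+\frac1W\sum_{k<n}Q_kc_k\Big)\xi_0=-\sum_{k<n}Q_k\zeta_k .$$
Since $Q_k\le1+o(1)$ and $Q_k\ge(1-o(1))Q_n$, the coefficient is at least $1/2$. Hence $\xi_0=O(1)$ and $\kappa=O(\min\sigma_k)$. Backward recursion gives $\xi_k=O(1)$ for all $k$.

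In both cases solve the stable components forward and the unstable components backward, either periodically or with zero end values. After division by the radii, both recursions contract by at least the factor $\nu^{1/4}$ and have bounded forcing. ∎

**Perturbation.** The exponent $\alpha$ enters through the next lemma.

**Lemma 2.2.** *Fix $H\ge1$. Let $p_k\in M$ for $k\in\mathbf Z/n$, let $\tau=o(1)$, and let $I\subset\mathbf Z/n$. Suppose $p_k=f_\tau(p_{k-1})$ for $k\notin I$. For $k\in I$ suppose there is $\sigma_k\le\sigma_*$ with*
$$|p_k-f_\tau(p_{k-1})|\le H\sigma_k^{1+2\beta},\qquad |p_k-p_l|\ge\tfrac12\sigma_k^{1+\beta}\quad(l\ne k).$$
*Then $(p_k)$ is an orbit of a diffeomorphism $g$ at $C^{1+\alpha}$ distance $o(1)$ from $f$. Its center multiplier $\lambda$ over $n$ steps satisfies*
$$\log\lambda\ge\sum_k\varphi(p_k)+H\sum_{k\in I}\sigma_k^\beta-O(n|\tau|^\theta).$$

*Proof.* Put $p_k'=f_\tau(p_{k-1})$ and $r_k=\sigma_k^{1+\beta}/8$. For $k\in I$ the balls $B(p'_k,r_k)$ are disjoint, and each contains no other $p'_l$. Let $\chi$ be a smooth function supported in the unit ball and equal to $1$ near $0$. Set
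$$Y(x)=\sum_{k\in I}\chi\Big(\frac{x-p_k'}{r_k}\Big)\Big(p_k-p_k'+2H\sigma_k^\beta\,\omega_{p_k'}(x-p_k')\,Z(p_k')\Big).$$
The $k$th term has $C^{1+\alpha}$ norm $O(\sigma_k^\beta r_k^{-\alpha})$, which is $o(1)$ by (2.2). The supports are disjoint, so $Y$ has norm $o(1)$ too. Take $g=\pi\circ(\mathrm{id}+Y)\circ f_\tau$.

The center bundle of $g$ is close to $E^c$, so $|\omega(v)|$ is comparable to $|v|$ on it. For $v$ in this bundle,
$$\omega_{p_k}(Dg\,v)=D(p_{k-1})\,\omega_{p_{k-1}}(v)\,\big(1+b_k+O(|\tau|^\theta)\big),$$
where $b_k=2H\sigma_k^\beta+O(\sigma_k^\theta)$ for $k\in I$ and $b_k=0$ otherwise. Multiply over $k$. ∎

When $I$ is empty, this is simply an estimate for a periodic orbit of $f_\tau$.

## 3. Proof of Theorem 1.5

Constants will be chosen in the following order. Two constants $A$ and $B$ come first, and then $\sigma_*$. Next take a barrier $t:N\to[m,\sigma_*^2]$. Intersecting with $V$, we may assume $N\subset V$. Finally take $a>0$ so small that each quantity $O(a)$ below is less than $m$, and points within $O(a)$ of $f(N)$ lie in $N$. No implied constant depends on $N$ or $a$. A state is *low* if its radius is at most $a$.

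**Paths and cycles.** Define
$$\varphi_\sigma(x)=\max_{y\in M}\{\varphi(y)-\sigma^{\theta-1}|x-y|\},\qquad \psi(\sigma)=\max\{0,\ \sigma^{2\beta}-\tfrac12a^{2\beta}\},$$
$$T(x,\sigma)=\sigma\exp\big(\varphi_\sigma(x)-\psi(\sigma)\big).$$
Clearly $\varphi_\sigma\ge\varphi$ on $M$, and $\varphi_\sigma$ is $\sigma^{\theta-1}$-Lipschitz. For a state $(x,\sigma)$, the Hölder bound on $\varphi$ places every maximizing $y$ within $O(\sigma)$ of $x$. It follows that $T$ increases with $\sigma$, that
$$T(x,\sigma)=D(x)\,\sigma\exp\big(-\psi(\sigma)+O(\sigma^\theta)\big), \tag{3.1}$$
and that for $|e|\le\sigma$ and $|\epsilon|\le1$,
$$\log\frac{T(x+e,\sigma e^\epsilon)}{T(x,\sigma)}=\epsilon+O(\sigma^{2\beta}|\epsilon|)+O(\sigma^{\theta-1}|e|). \tag{3.2}$$

A step from $(x,\sigma)$ to $(x',\sigma')$ is *regular* if
$$|x'-f(x)|\le\sigma^{1+2\beta},\qquad \sigma'=T(x,\sigma).$$
It is *marked* if the same conditions hold with $T$ replaced by $T\exp(B\sigma^\beta)$.

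A *path* of length $n\ge1$ is a sequence of states $(x_k,\sigma_k)$, $0\le k\le n$, with $\operatorname{dist}(x_0,M)\le\sigma_0/2$, in which at most one step is marked and the rest are regular. We write $T_k$ for the rule used at step $k$. A *cycle* is a path that ends at its initial state and contains a low state whose point lies in $N$.

Since each $T_k$ is increasing, we may *raise* a path: keep its points, increase $\sigma_0$, and recompute the other radii. They all increase, so the jumps remain admissible. The barrier keeps the radii from becoming too large.

**Lemma 3.1.** *Let $(x_k,\sigma_k)$, $0\le k\le n$, start at a low state with $x_0\in N$. Suppose all its steps are regular except at most three, which satisfy*
$$|x_{k+1}-f(x_k)|=O(\sigma_k^{1+\beta}),\qquad \sigma_{k+1}=T(x_k,\sigma_k)\exp O(\sigma_k^\beta).$$
*Then, for a fixed constant $C_1$ and all $k\ge1$,*
$$\sigma_k\le2\sigma_*^2,\qquad \operatorname{dist}(x_k,f(N))\le C_1(\sigma_k+a). \tag{3.3}$$

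*Proof.* Radii change by a bounded factor at each step. By induction on $n$ we may therefore assume that all are at most $\sigma_*$.

Let $k<n$ be a low index with $x_k\in N$. Let $l>k$ be the next low index, or $n$ if there is none. Then $\sigma_{k+1}=O(a)$, and $x_{k+1}$ is within $O(a)$ of $f(N)$.

For $k<i<l$ we have $\psi(\sigma_i)\ge\sigma_i^{2\beta}/2$. So Lemma 2.1(a) applies on $[k+1,l]$, with $\epsilon_i=O(\sigma_i^\beta)$ at the exceptional steps and $\epsilon_i=0$ elsewhere. It gives an orbit $(y_i)$ of $f$ with $|y_i-x_i|=O(\sigma_i)$. This orbit starts in $N$ and then lies in $f(N)$, which proves the second inequality on $[k+1,l]$.

Next, $t(y_{k+1})\ge m\ge\sigma_{k+1}$. The right side of (1.1) increases with $t$ when $t$ is small, and $\psi(\sigma_i)$ dominates errors of order $\sigma_i^\theta$. Hence (1.1) and (3.1) give, by induction,
$$t(y_i)\ge\sigma_i\exp\Big(-\sum_{k<h<i}\epsilon_h\Big)\ge\sigma_i/2 .$$
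This proves the first inequality. If $l$ is low, then $x_l\in N$ and we repeat the argument. ∎

Call a state *trapped* if it satisfies (3.3). All states of a cycle are trapped. Points within $o(1)$ of a trapped state lie in $V$. The hypothesis of the theorem therefore gives:

$(*)$ *No diffeomorphism at $C^{1+\alpha}$ distance $o(1)$ from $f$ has a center-expanding periodic point within $o(1)$ of a trapped state.*

**Closing a path.** We first show that a path which nearly closes has large capacity.

**Lemma 3.2.** *A path of trapped states with $|x_n-x_0|\le2\sigma_0^{1+\beta}$ and $\sigma_n\ge\sigma_0$ has capacity at least $1$.*

*Proof.* Suppose not. Redirect the last step to $(x_0,\sigma_0)$, obtaining a cyclic sequence. Let $s$ be its largest radius, and renumber so that $\sigma_0=\sigma_n=s$. In the notation of Lemma 2.1, $\sum j_k=O(1)$, and by (3.1),
$$\sigma_{k+1}\le D_k\sigma_ke^{\epsilon_k},\qquad \sum\epsilon_k=O(s^\beta). \tag{3.4}$$

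Put $\mu_k=\nu^{1/2}\min(1,D_k)$. For $0\le l<n$ define radii on $[l,n]$ by
$$\sigma^{(l)}_l=s,\qquad \sigma^{(l)}_{k+1}=\max(\sigma_{k+1},\ \mu_k\sigma^{(l)}_k).$$
They end at $s$, majorize the $\sigma_k$, satisfy (3.4), and have capacity $O(1)$. Replace $\sigma$ by $\sigma^{(0)}$. Then $\sigma_{k+1}\ge\mu_k\sigma_k$, and so $\sigma_k^{(l)}\le(s/\sigma_l)\sigma_k$.

We now construct successively shorter periodic orbits $y_l,\dots,y_n=y_l$ of maps $f_\tau$, satisfying
$$|y_k-x_k|+|\tau|=O(s^{-\beta}\sigma_k)\qquad(l\le k<n). \tag{3.5}$$
Lemma 2.1(b) provides the first, with $l=0$. For any such orbit,
$$\sum_{l\le k<n}\big(|\varphi(y_k)-\varphi(x_k)|+|\tau|^\theta\big)=O(s^{-\beta\theta}s^{3\beta})=O(s^{2\beta}). \tag{3.6}$$

Suppose $|y_i-y_n|\le s^{1+\beta}$ for some $l<i<n$. Apply Lemma 2.1(b) to the cyclic sequence $y_i,\dots,y_{n-1}$, with radii $s^\beta\sigma^{(i)}_k$. Its single jump has $j=O(1)$. The ratio conditions follow from (3.4) and (3.6). The condition on $\tau$ follows from (3.5), since $3\beta<1$. We obtain a shorter periodic orbit, having changed $y_k$ and $\tau$ by $O(s^\beta\sigma_k^{(i)})$.

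By (3.4), (3.6) and Lemma 2.2 with $I$ empty, the logarithm of its center multiplier is at least $\log(s/\sigma_i)-o(1)$. So $(*)$ forces $\sigma_i\ge s/2$, and the changes just made are $O(s^\beta\sigma_k)$. Only $O(s^{-2\beta})$ indices have $\sigma_i\ge s/2$, and each is used at most once. Thus (3.5) persists, with a fixed constant.

When the process stops, $y_n$ is at distance greater than $s^{1+\beta}$ from every other point of the orbit. By (3.4) and (3.6), $\sum\varphi(y_k)\ge-O(s^\beta)$. Lemma 2.2, with $I=\{n\}$ and $H$ large, makes the orbit center-expanding. This contradicts $(*)$. ∎

**Lemma 3.3.** *There is $A\ge1$, independent of $B$, with the following property. If a path of trapped states of length $n$ satisfies*
$$|x_n-x_0|\le2\sigma_0^{1+\beta},\qquad \sigma_n\ge\sigma_0\exp(A\sigma_0^\beta),$$
*then there is a cycle of length $n$.*

*Proof.* Put $\eta=\sigma_0^\beta$, $v=x_n-x_0$ and $w_k=x_{k+1}-f(x_k)$. By Lemma 3.2 the capacity is at least $1$, so $n\ge\sigma_*^{-2\beta}$.

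*Step 1: removing the unstable part of $v$.* For a large constant $R$, let
$$\delta_k=R\eta\,(\sigma_0/\sigma_n)\,\nu^{(n-k)/2}.$$
Take any $e_k^u\in E^u_{x_k}$ with $|e^u_k|\le\delta_k\sigma_k$, for $0\le k\le n$. Starting from $e_0^{cs}=0$ and $\sigma_0'=\sigma_0$, and writing $e_k=e^{cs}_k+e^u_k$, define recursively
$$z_k=f(x_k+e_k)-f(x_k)-L_ke_k+\big((\sigma_k'/\sigma_k)^{1+2\beta}-1\big)w_k,$$
$$e^{cs}_{k+1}=L_ke_k^{cs}+P^{cs}_{x_{k+1}}z_k,\qquad \sigma'_{k+1}=T_k(x_k+e_k,\sigma_k').$$

On $E^s\oplus E^c$ use the norm $\|e\|=|P^se|+|\omega(e)|$, for which $L_k$ has norm at most $D_k$. Put
$$m_k=\|e_k^{cs}\|/\sigma_k+|\log(\sigma'_k/\sigma_k)|.$$
By (2.1), (3.1) and (3.2), $|z_k|=o(1)(m_k+\delta_k)\sigma_k$ and $m_{k+1}\le m_k+o(1)(m_k+\delta_k)$. Since $\delta_{k+1}=\nu^{-1/2}\delta_k$, induction gives $m_k=o(1)\delta_k$.

Now define, going backward,
$$\hat e_n^u=P^u_{x_n}(e_0-v),\qquad \hat e^u_k=(L_k|E^u)^{-1}\big(\hat e^u_{k+1}-P^u_{x_{k+1}}z_k\big).$$
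We have $|\hat e^u_n|=O(R\nu^{n/2}+2)\,\eta\sigma_0$, which is at most $\delta_n\sigma_n$ if $R$ is large and $\sigma_*$ is small. Backward induction gives
$$|\hat e_k^u|/\sigma_k\le(\nu+o(1))\delta_{k+1}\le\delta_k .$$
So the continuous map $e^u\mapsto\hat e^u$ has a fixed point.

At the fixed point, $e_{k+1}=L_ke_k+z_k$. The points $x_k'=x_k+e_k$ therefore have jumps $(\sigma'_k/\sigma_k)^{1+2\beta}w_k$, which are admissible for the radii $\sigma'_k$. The new gap $v'=v+e_n-e_0$ has length $O(\eta\sigma_0)$, and $P^u_{x_n}v'=0$.

Dropping the primes, we now have
$$|v|=O(\eta\sigma_0),\qquad |P^u_{x_0}v|=O(\eta\sigma_0^{1+\theta}),\qquad \sigma_n\ge\sigma_0e^{(A-1)\eta},$$
and the capacity is at least $1-o(1)$.

*Step 2: spreading the rest of $v$ along the path.* Put $S_k=\sum_{i<k}\sigma_i^{2\beta}$, and let $l<n$ be the first index with $S_l\ge1/2$. Let $v_0=P^{cs}_{x_0}v$ and $v_{k+1}=L_kv_k$. Since $D_k\sigma_k/\sigma_{k+1}\le\exp O(\sigma_k^{2\beta})$, we have $|v_k|=O(\eta\sigma_k)$ for $k\le l$. Define a cyclic sequence by
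$$y_0=x_n,\qquad y_k=x_k+(1-S_k/S_l)v_k\quad(0<k<l),\qquad y_k=x_k\quad(l\le k\le n).$$
By (2.1) there is $C_2\ge1$ such that
$$|y_{k+1}-f(y_k)|\le(1+C_2\eta)\sigma_k^{1+2\beta}\qquad(k<l).$$

We allow for these larger jumps by enlarging the radii. Put $\rho_k=\sigma_ke^{\epsilon_k}$ for $k<n$ and $\rho_n=\rho_0$, where
$$\epsilon_k=C_2\eta\, e^{C_3(1-S_k)}\quad(k<l),\qquad \epsilon_k=0\quad(l\le k<n).$$
Then $|y_{k+1}-f(y_k)|\le\rho_k^{1+2\beta}$ for all $k$. For $k<l$, (3.2) gives
$$\log\frac{T_k(y_k,\rho_k)}{\sigma_{k+1}}\ge\epsilon_k\big(1-O(\sigma_k^{2\beta})\big)\ge\epsilon_{k+1},$$
provided $C_3$ is large. The extra factor at a marked step increases with the radius, so it only helps. Thus $C_2$ and $C_3$ are independent of $A$ and $B$.

Take $A=1+C_2e^{C_3}$, so that $\rho_0\le\sigma_n$. Then
$$\rho_{k+1}\le T_k(y_k,\rho_k)\qquad(k\in\mathbf Z/n). \tag{3.7}$$

*Step 3: restoring equality.* The $T_k$ are continuous and increasing, so (3.7) has a greatest solution $\hat\rho\ge\rho$ with entries at most $\sigma_*$. It satisfies
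$$\hat\rho_{k+1}=\min\big(\sigma_*,\,T_k(y_k,\hat\rho_k)\big).$$

Suppose no $\hat\rho_k$ is low. Then Lemma 2.1(a) gives a nearby periodic orbit of $f$. By (3.1), the logarithm of its center multiplier is at least $\frac14\sum\hat\rho_k^{2\beta}-o(1)>0$, contrary to $(*)$.

So some $\hat\rho_k\le a$. The corresponding original state was trapped, had radius at most $2a$, and has moved by $O(a)$. Hence $y_k\in N$. Starting from this index, Lemma 3.1 shows inductively that the bound $\sigma_*$ is never reached. Therefore $(y_k,\hat\rho_k)$ is a cycle. ∎

Now fix $B=2A(4\max D)^\beta$.

**Corollary 3.4.** *If a path of trapped states has no marked step, the conclusion of Lemma 3.3 holds under the weaker assumptions*
$$|x_n-x_0|\le2\sigma_0^{1+\beta},\qquad \sigma_n\ge\sigma_0\exp(-A\sigma_0^\beta).$$

*Proof.* Mark the last step. Since $\sigma_{n-1}\ge\sigma_0/(4\max D)$, this multiplies $\sigma_n$ by at least $\exp(2A\sigma_0^\beta)$. Lemmas 3.2 and 3.3 now apply, because their proofs use (3.3) only for $k<n$. ∎

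**A shortest cycle.** Suppose $E^c$ is not uniformly contracted on $K$. By compactness there is $x\in K$ such that $U_k=\sum_{i<k}\varphi(f^ix)\ge0$ for all $k$. Put $a_0=2^{-1/(2\beta)}a$, so that $\psi=0$ on $(0,a_0]$.

For some $k_0$ there are infinitely many $j\ge k_0$ with
$$U_j\ge\max_{k_0\le k\le j}U_k-a_0^\beta .$$
If $U$ is unbounded, take its record times. Otherwise take times at which $U$ approaches its upper limit. Choose two of these times $i<j$ with $|f^ix-f^jx|\le a_0^{1+\beta}$.

Follow the orbit from $f^ix$ to $f^jx$ by regular steps, starting with radius $a_0$. All states are trapped, by Lemma 3.1 and because $K\subset f(N)$. Since $\varphi_\sigma\ge\varphi$ and $T$ is increasing, the radius at $f^kx$ is at least
$$a_0\exp\Big(U_k-\max_{i\le h\le k}U_h\Big).$$
Corollary 3.4 therefore shows that a cycle exists.

Take a cycle of least length. We claim that
$$|x_k-x_l|>\max(\sigma_k,\sigma_l)^{1+\beta}\qquad(k\ne l). \tag{3.8}$$
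Suppose a pair violates (3.8). Name it so that the arc from $k$ to $l$ contains no marked step.

If $\sigma_l\ge\sigma_k\exp(-A\sigma_k^\beta)$, raise this arc to initial radius $\max(\sigma_k,\sigma_l)$. Its final radius is at least $\sigma_l$, so it satisfies the inequalities of Corollary 3.4.

Otherwise raise the complementary arc, from $l$ to $k$, to initial radius $\sigma_k\exp(-A\sigma_k^\beta)$. Its final radius is at least $\sigma_k$, so it satisfies the inequalities of Lemma 3.3.

In either case the raised arc consists of trapped states. To see this, start at a low state of the cycle and go forward to whichever of $k,l$ has the larger radius. Replace that state by the first state of the raised arc, and continue along the arc. The resulting sequence has at most two marked steps and one altered step, so Lemma 3.1 applies.

We thus obtain a shorter cycle, which is impossible. This proves (3.8).

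Finally, summing the logarithm of (3.1) around the cycle gives $\sum\varphi(x_k)\ge-O(\sum\sigma_k^\beta)$. By (3.8), Lemma 2.2 applies to $p_k=\pi x_k$, with $\tau=0$, $I=\mathbf Z/n$ and $H$ large. It produces a center-expanding periodic orbit, contradicting $(*)$. ∎

## 4. Proof of Theorem 1.3 when the conjugacies approach the identity

Sufficiency in Theorem 1.3 is contained in Theorem 1.2. From now on $f$ is $C^{1+\alpha}$-stable, and $\mathcal U$ is a small open $C^{1+\alpha}$ neighborhood of $f$ consisting of maps conjugate to $f$. The first four lemmas need no assumption on the conjugacies.

**Lemma 4.1.** *Every periodic orbit of every $g\in\mathcal U$ is hyperbolic.*

*Proof.* The number of fixed points of $g^n$ is constant on $\mathcal U$, and it is finite by the Kupka–Smale theorem. Suppose $p$ has period $n$ and center multiplier $1$. Perturb $g$ near $p$, keeping all fixed points of $g^n$, so as to make the multiplier larger than $1$ or smaller than $1$. Neither perturbation creates a fixed point, so both preserve the fixed point index of $p$. But the two resulting indices have opposite signs. ∎

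Consequently periodic orbits continue along arcs in $\mathcal U$, and they remain center-contracting or center-expanding.

**Lemma 4.2.** *For every sufficiently small $\rho>0$ the following holds. Let $x_k,y_k,p_k\in M$ for $k\in\mathbf Z$, with $x_k$ and $y_k$ within $\rho$ of $p_k$. Let $-\rho\le s<\tau\le\rho$, put $\kappa=\tau-s$, and assume*
$$|x_{k+1}-f_s(x_k)|\le\rho\kappa,\qquad |y_{k+1}-f_\tau(y_k)|\le\rho\kappa .$$
*Put $t_k=\omega_{p_k}(y_k-x_k)$. Then $|y_k-x_k|=O(|t_k|+\kappa)$, and $t_k\ge0$ implies $t_{k+1}\ge\kappa/2$.*

*Proof.* With $v_k=y_k-x_k$ and $L_k$ taken along $(p_k)$,
$$v_{k+1}=L_kv_k+\kappa X(p_{k+1})+O(\rho^\theta)(|v_k|+\kappa). \tag{4.1}$$
Put $a_k=|P^sv_k|$, $b_k=|P^uv_k|$, $c_k=|t_k|+R\kappa$ and $n_k=\max(a_k,b_k,c_k)$. Given a small $\epsilon$, take $R$ large and then $\rho$ small. Up to errors of at most $\epsilon n_k$,
$$a_{k+1}\le\nu\min(1,D_k)a_k,\qquad b_{k+1}\ge\nu^{-1}\max(1,D_k)b_k,$$
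$$\min(1,D_k)c_k\le c_{k+1}\le\max(1,D_k)c_k .$$

If $n_k=b_k$ at some time, this persists and $b_k$ grows exponentially, which is impossible. Next, $n_k=c_k$ implies $n_{k+1}=c_{k+1}$. So if $n_k>c_k$ at some time, then $n_i=a_i$ for all $i\le k$, and $a_i$ grows exponentially backward. That too is impossible.

Thus $n_k=c_k$ for all $k$, which is the first assertion. The second follows by applying $\omega$ to (4.1). ∎

In particular, suppose the $f$-orbit of $x$ and the $f_\tau$-orbit of $y$ stay $\rho$-close for all time, where $0<\tau\le\rho$. Write $t(x,y)=\omega_x(y-x)$. Since $f$ is $C^2$ and $\omega_{fx}\circ Df=D(x)\,\omega_x$, Taylor's formula and Lemma 4.2 give
$$t(fx,f_\tau y)\ge D(x)\,t(x,y)-C_0\,t(x,y)^2+\tau/2. \tag{4.2}$$

**Lemma 4.3.** *There is $c_0>0$ such that the following holds for small $\rho$. Let $g$ be $\rho$-close to $f$ in $C^1$. Let $p(s)$ be a continuation of hyperbolic periodic points of $g_s$, with $|s|\le\rho$ and $|p(s)-p|\le\rho$. Then $\omega_p(\dot p(s))\ge c_0$ in the center-contracting case, and $\omega_p(\dot p(s))\le-c_0$ in the center-expanding case.*

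*Proof.* Along the orbit, $\dot p_{k+1}=Dg_s\,\dot p_k+X(p_{k+1})$. Decompose this equation in the splitting of $g_s$. The two strong components are uniformly bounded.

In the contracting case the center component is a sum over the past, with all terms positive. In the expanding case it is a sum over the future, with all terms negative. In both cases the first term is bounded away from $0$. Finally, the splitting of $g_s$ at $p(s)$ tends to that of $f$ at $p$ as $\rho\to0$. ∎

Call a class *contracting* or *expanding* if $E^c$ is uniformly contracted or expanded on it.

**Lemma 4.4.** *Suppose every class is contracting or expanding, and no orbit goes from a contracting class to an expanding one. Then $f$ satisfies Axiom A and strong transversality.*

*Proof.* Each class is hyperbolic. So is the maximal invariant set in a small neighborhood of it, and that set contains every class passing sufficiently near. By compactness $CR(f)$ is hyperbolic, which implies Axiom A [19].

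At any point, the tangent spaces of the stable and unstable manifolds contain $E^s$ and $E^u$ respectively. The first contains $E^c$ if the forward limit set lies in a contracting class. The second contains $E^c$ if the backward limit set lies in an expanding class. By assumption one of these holds. ∎

**Proposition 4.5.** *Suppose there are $\tau_i\downarrow0$ and homeomorphisms $h_i\to\mathrm{id}$ with $h_if=f_{\tau_i}h_i$. Then $f$ satisfies Axiom A and strong transversality.*

*Proof.* Put $t_i(x)=t(x,h_ix)$. For large $i$, (4.2) shows that $f$ maps $\{t_i\ge0\}$ into $\{t_i\ge\tau_i/2\}$. Thus $N_i=\{t_i>\tau_i/4\}$ is a trapping region. As in [9], chain transitivity forces each class $K$ either to lie in $N_i$ or to satisfy $t_i<0$ throughout.

Suppose $K\subset N_i$ for infinitely many $i$. Then the $t_i$ are small barriers for $K$. We verify the other hypothesis of Theorem 1.5.

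Choose $\delta\ll\rho$ so that $g_s\in\mathcal U$ whenever $g$ is near $f$ and $|s|\le\delta$. Then fix one of these indices $i$, so large that $\tau=\tau_i$ and $\rho_1=\sup|h_i-\mathrm{id}|$ are much smaller than $\delta$. Take $V=N_i$.

Let $g$ be very close to $f$, and suppose it has a center-expanding periodic orbit $(p_k)$ meeting $V$. The whole orbit then lies in $V$. Continue it to an orbit $p_k(s)$ of $g_s$, for $-\delta\le s\le0$, and put
$$y_k=h_i(p_k),\qquad u_k(s)=\omega_{p_k}\big(y_k-p_k(s)\big).$$
Then $u_k(0)>0$. By uniform continuity of $h_i$, the sequence $(y_k)$ is a $\rho\tau$-pseudo-orbit of $f_\tau$. Likewise $(p_k(s))$ is a $\rho\tau$-pseudo-orbit of $f_s$.

Let $[s_0,0]\subset[-\delta,0]$ be the largest interval on which $u_k(s)\ge0$ and $|p_k(s)-p_k|\le\rho$ for all $k$. On it, Lemmas 4.2 and 4.3 give
$$\tau/2\le u_k(s)\le u_k(0)-c_0|s|,\qquad |p_k(s)-p_k|=O(\rho_1+\tau+\delta)<\rho .$$
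Hence $s_0=-\delta$, and so $u_k(0)\ge c_0\delta$. This is false, since $u_k(0)=O(\rho_1)$. Theorem 1.5 now shows that $K$ is contracting.

Suppose instead that $t_i<0$ on $K$ for infinitely many $i$. Replace $f,Z,X$ by $f^{-1},-Z,-X$. The homeomorphism $X_{-\tau_i}h_i$ conjugates $f^{-1}$ to $X_{-\tau_i}f^{-1}$. The associated function is $-\omega_x(X_{-\tau_i}h_ix-x)$, which exceeds $-t_i(x)$ and so is positive on $K$. By the previous case, $K$ is expanding for $f$.

No class is both contracting and expanding. So for all large $i$, the function $t_i$ is positive on a given contracting class and negative on a given expanding class. Since $\{t_i\ge0\}$ is forward invariant, no orbit goes from the first to the second. Apply Lemma 4.4. ∎

## 5. Proof of Theorem 1.3 in the general case

For each small $\tau$, choose a conjugacy $H_\tau$ from $f$ to $f_\tau$. The space $C(M,M)$ has a countable base, and any set of reals has only countably many points isolated from the right. So for all but countably many $\tau_0$, there are $\tau_i\downarrow\tau_0$ with $H_{\tau_i}\to H_{\tau_0}$.

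Proposition 4.5 applies to $f_{\tau_0}$, with the conjugacies $H_{\tau_i}H_{\tau_0}^{-1}$. Thus $f$ is *conjugate* to a diffeomorphism satisfying Axiom A and strong transversality. It remains to prove that $f$ itself is hyperbolic. We need the following result.

**Theorem 5.1** (Nitecki [12]). *Let $F$ satisfy Axiom A and strong transversality, and let $\epsilon>0$. For every diffeomorphism $G$ sufficiently $C^0$-close to $F$, there is a continuous map $k$, $\epsilon$-close to the identity, with $kG=Fk$. The same holds for homeomorphisms $G$.*

This property is invariant under conjugacy, so $f$ has it. By the same invariance and the standard theory of Axiom A maps [19]:

- Periodic points are dense in $CR(g)$ for every $g\in\mathcal U$.
- The map $f$ is expansive on $CR(f)$ and has finitely many classes.
- The periodic points of each class have a common unstable dimension, which is $\dim E^u$ or $\dim E^u+1$.
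- Along an orbit going from one class to another, this dimension cannot increase.

Let $K$ be the union of the classes of unstable dimension $\dim E^u$. Their periodic points are center-contracting. Let $\Lambda$ be the union of their unstable sets. By the filtration theorem [19], $\Lambda$ is compact and invariant, it has arbitrarily small trapping neighborhoods, and $\Lambda\cap CR(f)=K$. We check the two hypotheses of Theorem 1.5.

**Periodic orbits of nearby maps.** Take a trapping region $V\supset\Lambda$ with $\overline V\cap CR(f)=K$. Join a nearby $g$ to $f$ by the arc $\pi\circ((1-r)f+rg)$, $0\le r\le1$, which lies in $\mathcal U$.

A periodic orbit of $g$ meeting $V$ continues along this arc. Throughout, it is a closed pseudo-orbit of $f$ with small jumps, so it stays near $CR(f)$. By connectedness it stays near $K$, and it ends in $K$. By Lemma 4.1 it was center-contracting all along.

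**Barriers.** Given a small $\epsilon>0$, choose $\tau>0$ so small that for $0\le s\le\tau$ there is a continuous map $k_s$, $\epsilon$-close to the identity, with $k_sf_s=fk_s$. Take $k_0=\mathrm{id}$. Each $k_s$ is onto, being homotopic to the identity. Put $\hat t(y)=t(k_\tau y,y)$. This function is continuous and satisfies (4.2).

Let $q$ be a periodic point of $f_\tau$ with $p=k_\tau q\in K$. Continue it to $q(s)$, $0\le s\le\tau$. By expansiveness, the periodic point $k_sq(s)$ of $f$ is locally constant in $s$. Hence $q(0)=p$, and $q(s)$ stays within $\epsilon$ of $p$. Lemma 4.3 gives $\hat t(q)>0$.

By density of periodic points, $\hat t\ge0$ on $CR(f_\tau)\cap k_\tau^{-1}\Lambda$. By (4.2), $\hat t\ge\tau/2$ there. Every point of $k_\tau^{-1}\Lambda$ has its backward limit set in that set. So (4.2) gives $\hat t\ge\tau/2$ on all of $k_\tau^{-1}\Lambda$.

By compactness, $\hat t>\tau/4$ on $k_\tau^{-1}N$ for some trapping region $N\supset\Lambda$. The function
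$$x\longmapsto\min\{\hat t(y):k_\tau y=x\},\qquad x\in N,$$
lies between $\tau/4$ and $O(\epsilon)$. It satisfies (1.1), because $k_\tau^{-1}(fx)=f_\tau(k_\tau^{-1}x)$. Thus $K$ has small barriers.

Theorem 1.5 shows that the classes in $K$ are contracting. The same argument for $f^{-1}$ shows that the remaining classes are expanding. No orbit goes from the former to the latter, so Lemma 4.4 completes the proof. ∎

**Remark 5.2.** The restriction on $\alpha$ comes from Lemma 2.2, where the derivative is changed by $\sigma^\beta$ inside a ball of radius about $\sigma^{1+\beta}$. The value $\theta/6$ has not been optimized. However, these perturbations are not small in $C^2$, so the argument does not decide the conjecture for $r\ge2$.

## References

1. C. Bonatti and S. Crovisier, Récurrence et généricité, *Invent. Math.* 158 (2004), 33–104.
2. J. Correa and E. R. Pujals, Hölder stability for $C^r$ central translations, arXiv:1412.4830.
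3. S. Crovisier, Birth of homoclinic intersections: a model for the central dynamics of partially hyperbolic systems, *Ann. of Math.* 172 (2010), 1641–1677.
4. J. Franks, Necessary conditions for stability of diffeomorphisms, *Trans. Amer. Math. Soc.* 158 (1971), 301–308.
5. J. Franks, Absolutely structurally stable diffeomorphisms, *Proc. Amer. Math. Soc.* 37 (1973), 293–296.
6. S. Gan, A generalized shadowing lemma, *Discrete Contin. Dyn. Syst.* 8 (2002), 627–632.
7. S. Gan and Y. Shi, $C^r$-closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle, arXiv:2004.06855.
8. S. Hayashi, Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows, *Ann. of Math.* 145 (1997), 81–137.
9. M. W. Hirsch, Chain transitive sets for smooth strongly monotone dynamical systems, *Dynam. Contin. Discrete Impuls. Systems* 5 (1999), 529–543.
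10. M. W. Hirsch, C. Pugh and M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.
11. R. Mañé, A proof of the $C^1$ stability conjecture, *Publ. Math. IHÉS* 66 (1988), 161–210.
12. Z. Nitecki, On semi-stability for diffeomorphisms, *Invent. Math.* 14 (1971), 83–122.
13. J. Palis and S. Smale, Structural stability theorems, in *Global Analysis*, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 223–231.
14. C. Pugh, M. Shub and A. Wilkinson, Hölder foliations, revisited, *J. Mod. Dyn.* 6 (2012), 79–120.
15. E. R. Pujals, Some simple questions related to the $C^r$ stability conjecture, *Nonlinearity* 21 (2008), T233–T237.
16. E. R. Pujals and M. Sambarino, Homoclinic tangencies and hyperbolicity for surface diffeomorphisms, *Ann. of Math.* 151 (2000), 961–1023.
17. J. Robbin, A structural stability theorem, *Ann. of Math.* 94 (1971), 447–493.
18. Y. Shi and X. Wang, $C^r$-chain closing lemma for certain partially hyperbolic diffeomorphisms, arXiv:2210.15896.
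19. M. Shub, *Global Stability of Dynamical Systems*, Springer, 1987.
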